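\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cW}{\mathcal{W}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Herm}{Herm}
\newtheorem*{thmn}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
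\title[Sato-Tate in partial weight one]{The Sato-Tate Conjecture for Hilbert
modular forms of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ramanujan and Sato-Tate conjectures for non-CM Hilbert modular
forms of partial weight one. Equidistribution holds jointly for any finite
number of twist-inequivalent Hilbert modular forms, of regular weight or not,
and jointly with Frobenius classes in any finite Galois extension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Sato-Tate conjecture describes how the Hecke eigenvalues of a modular form
vary with the prime. Take a non-CM newform of weight $k\ge2$ whose nebentypus
has order $m$. At each good prime, the normalised roots of the Hecke polynomial
give a conjugacy class in the group $U(2)_m$ of unitary matrices $g$ with
$(\det g)^m=1$. The conjecture says that these classes are equidistributed for
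Haar measure. Building on \cite{HSBT}, Gee \cite{Gee} proved this for $k=2,3$
when some local component is a twist of the Steinberg representation. Both
restrictions were removed in \cite{BLGHT}, and \cite{BLGG} treats Hilbert
modular forms all of whose weights are at least $2$. The symmetric powers of
such forms are now known to be automorphic \cite{NT}, which gives error terms
\cite{Tho}. Two such forms are known to be independent \cite{Har,Won}, and
independence from Frobenius classes is known for soluble extensions \cite{MM}
and in some further cases \cite{Won}.

These results rest on automorphy lifting theorems, which need distinct
Hodge-Tate weights. That excludes three natural cases: products of three or
more forms, twists by general Artin representations, and forms having weight
one at some infinite place. In the last case, to our knowledge, even the
Ramanujan conjecture was open, the best exponent being the $7/64$ of \cite{BB}.
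We settle all three cases. Lifting theorems are used only in dimension two, to
prove base change. The step from base change to symmetric powers is analytic.

We now outline the argument. Sections \ref{notation} and \ref{forms} collect
known results. In section \ref{real} we show that, after a finite extension, a
Hilbert modular form has a base change to every totally real field in which a
fixed prime splits. Base change by congruences is an idea of Hida and of
Dieulefait \cite{Die}. We use Taylor's potential modularity method \cite{Tay},
and in partial weight one a classicality argument in the spirit of
\cite{BT,Pil}.

In section \ref{signature} we pass to arbitrary number fields. We sum the
Whittaker expansions of the putative base changes to $K[t]/P$ over all
polynomials $P$ of degree $n$. The result is a sum of Jacquet-Rallis orbital
integrals \cite{JR}, twisted by a character of the ideles which is not
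automorphic. Base change in degrees less than $n$ makes this sum invariant under
a Fourier transform, and that transform carries polynomials with real roots to
polynomials of any signature. The induction is modelled on the local arguments
of Zhang \cite{Zha} and Beuzart-Plessis \cite{Beu}.

In section \ref{tensor} we show that base change to all fields implies the
automorphy of the tensor product with a cuspidal representation of $\GL_d$. Here
a similar sum, related to the trace formula of Jacquet and Zagier \cite{JZ}, is
identified with an average of triple product $L$-functions. Finally, section
\ref{ST} deduces the Ramanujan conjecture, by Langlands' tensor power argument,
and then equidistribution.

To state the result, let $K$ be totally real. By a \emph{Hilbert modular form}
we mean a non-dihedral unitary cuspidal representation $\pi$ of $\GL_2(\A_K)$,
with central character of finite order, which at each $v|\infty$ is the discrete
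series or limit of discrete series of weight $k_v\ge1$. We require the $k_v$ to
have the same parity and not all to be $1$. (Forms of parallel weight one
correspond to Artin representations.) Given such $\pi_1,\dots,\pi_r$, let $L/K$
be any finite Galois extension such that their central characters $\omega_j$
factor through $\Gal(L/K)$, and put
\[
\mathbb G=\{(g_1,\dots,g_r,\gamma)\in U(2)^r\times\Gal(L/K):
\det g_j=\omega_j(\gamma)\}.
\]

\begin{thmn}
Let $\pi_1,\dots,\pi_r$ be Hilbert modular forms over $K$, no two of which are
twists of each other. Then every local component of every $\pi_j$ is tempered.
The conjugacy classes in $\mathbb G$ formed by the Satake parameters of the
$\pi_{j,v}$ and the Frobenius at $v$ are equidistributed for Haar measure, as
$v$ runs over the unramified places ordered by norm.
\end{thmn}

For $K=\Q$ and $r=1$ this contains the theorem of \cite{Gee}. We obtain no error
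term. We also prove nothing for Maass forms, because we cannot start the base
change argument for them.

\section{Notation and assumptions}\label{notation}
For a number field $K$, fix a nontrivial character $\psi$ of $\A_K/K$, and use
$\psi\circ\tr$ on extensions of $K$. We write $\cS$ for Schwartz functions on a
smooth affine variety, and Fourier transforms use self-dual measures. If $\pi$
is a representation of $\GL_2(\A_K)$ and $F/K$ is a finite \'etale algebra, then
$\pi_F$ is the product of the local base changes. We say that $\pi$ \emph{has
base change to} $F$ if $\pi_F$ is cuspidal automorphic on each field factor of
$F$.

We freely use Rankin-Selberg theory \cite{JPSS,Jac,JS}. This includes strong
multiplicity one for isobaric sums, non-vanishing on $\Re s=1$, and the bound
$|\alpha|<Nv^{1/2}$ for Satake parameters of unitary cuspidal representations. A
completed $L$-function $\Lambda$ is \emph{nice} if it is entire, bounded in
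vertical strips, and satisfies the expected functional equation. Ours will be
ratios of entire functions of finite order, so boundedness will follow from the
other two properties.

\begin{theorem}[\cite{CPS}]\label{converse}
Let $\Xi$ be an irreducible admissible representation of $\GL_m(\A_K)$, with
automorphic central character and with Euler product convergent in a half-plane.
Let $S$ be a finite set of finite places and $\eta$ a Hecke character. Suppose
that $\Lambda(s,\Xi\times(\tau\otimes\eta))$ is nice for every unitary cuspidal
$\tau$ of rank less than $m$ which is unramified at $S$. Then $\Xi$ agrees
outside $S$ with an automorphic representation.
\end{theorem}

Let $N,\bar N,T\subset\GL_n$ be the upper unipotent, lower unipotent and
diagonal subgroups. On $N$ and $\bar N$ we write $\psi$ for $\psi$ of the sum of
the entries adjacent to the diagonal. A generic irreducible representation
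$\sigma$ over a local field has a Bessel distribution $B_\sigma$. This is its
matrix coefficient formed from Whittaker functionals for $N$ and $\bar N$. On
the open cell $NT\bar N$ it is given by a distribution $j_\sigma$ on $T$.

\begin{lemma}[{\cite[Appendix A]{FLO}, \cite{Sha}}]\label{bessel}
The distribution $j_\sigma$ is nonzero.
\end{lemma}

\section{Hilbert modular forms}\label{forms}
Let $\pi$ be a Hilbert modular form over $K$. For each prime $p$ fix
$\iota:\overline\Q_p\simeq\C$. We say that $\pi$ has \emph{partial weight one}
if some $k_v=1$, and then we write $k_v=2m_v+1$. If the weights are even, the
next statement is to be read after twisting $\pi$ by $|\det|^{1/2}$.

\begin{theorem}\label{galois}
There is a semisimple, totally odd
$\rho:\Gal(\overline K/K)\to\GL_2(\overline\Q_p)$ with these properties.
\begin{enumerate}
\item At $v\nmid p$, it matches the parameter of $\pi_v$ up to
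semisimplification, and it is unramified if $\pi_v$ is.
\item Its Hodge-Tate-Sen weights are the integers determined by $\pi_\infty$. In
odd weight they are $\pm m_v$.
\item If $v|p$ and $\pi_v$ is unramified with distinct Satake parameters, then
$\rho$ is crystalline at $v$, with these as Frobenius eigenvalues.
\end{enumerate}
\end{theorem}
In regular weight this is standard, and local-global compatibility holds at all
places. In partial weight one, (1) is in \cite{Jar}, while (2) and (3) are the
case $n=2$ of the theorem of \cite{BP} on weakly regular representations.

\begin{lemma}\label{dense}
The projective image of $\rho$ is Zariski dense in $\mathrm{PGL}_2$.
\end{lemma}
\begin{proof}
Otherwise $\rho$ is a sum of two characters on an open subgroup, and these have
different Sen weights somewhere. So $\rho$ is a sum of characters, or is induced
from a character of a quadratic extension. Characters with integral Sen weights
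come from Hecke characters, so $\pi$ would be non-cuspidal or dihedral.
\end{proof}

\begin{lemma}\label{primes}
Given $\pi_1,\dots,\pi_r$, there are arbitrarily large primes $p$, split
completely in $K$, such that each $\pi_j$ is unramified with distinct Satake
parameters above $p$, and each $\rhobar_j$ has image containing a conjugate of
$\SL_2(\F_p)$.
\end{lemma}
\begin{proof}
By Lemma \ref{dense} and \cite{Ser81}, the Satake parameters are distinct at a
set of places of density one. It remains to check the last condition for large
$p$ satisfying the others. In regular weight this is
\cite[Proposition 3.8]{Dim}.

In partial weight one we argue in the same way, using Theorem \ref{galois}(3)
and Fontaine-Laffaille theory. A constituent character of $\rhobar$ would have
inertial weights $\pm m_v$ above $p$, and ramification of bounded order
elsewhere. Then $\prod_v u_v^{\pm em_v}\equiv1$ for all units $u$, with $e$
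fixed. These exponents are not all equal, so this fails for large $p$. Inertia
at a place with $m_v>0$ has large projective order, which excludes the
exceptional subgroups. It also shows that a quadratic field from which $\rhobar$
is induced is unramified above $p$, so lies in a fixed finite set. If this
happened for infinitely many $p$, then $\pi$ would be dihedral. Dickson's
classification finishes the proof.
\end{proof}

The last condition persists over every totally real extension, because the
conjugates of complex conjugation generate a group containing $\SL_2(\F_p)$.

\section{Base change to totally real fields}\label{real}
\subsection{}
Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with
uniformiser $\varpi$. The next statement is the two-dimensional case of Theorems
2.3.2, 4.2.1 and 4.4.1 of \cite{BLGGT}, combined with soluble base change.
Recall that potentially Barsotti-Tate representations \cite{GK}, ordinary
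crystalline ones, and crystalline ones in the Fontaine-Laffaille range are
potentially diagonalisable.

\begin{theorem}\label{lifting}
Let $F$ be totally real and $p\ge7$. Let $\rhobar$ be a two-dimensional mod $p$
representation of $\Gal(\overline F/F)$ whose image contains $\SL_2(\F_p)$.
Suppose that, over some soluble totally real extension, it has a modular
potentially Barsotti-Tate lift.
\begin{enumerate}
\item Every finitely ramified lift which is potentially diagonalisable above
$p$, with distinct Hodge-Tate weights, is modular.
\item Fix the determinant and a finite set of ramified places. At each $w|p$ fix
a union of potentially diagonalisable components of a crystalline lifting ring
with distinct weights. Then the global deformation ring is finite over $\cO$.
\end{enumerate}
\end{theorem}

Fix $\pi_1,\dots,\pi_r$, and two large primes $p\ne p'$ as in Lemma
\ref{primes}.

\begin{lemma}\label{Kprime}
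There is a totally real Galois extension $K'/K$, in which $p$ and $p'$ split
completely, with the following property. If $F/K$ is totally real and $FK'/F$ is
soluble, then the restrictions to $F$ of all the $\rhobar_j$, modulo $p$ and
modulo $p'$, satisfy the hypotheses of Theorem \ref{lifting}.
\end{lemma}
\begin{proof}
Let $C/\Q$ be an elliptic curve of conductor $37$ with surjective mod $3$ and
mod $7$ representations. It is modular over every totally real field
\cite[Theorem 3]{FLS}. Choose a soluble totally real Galois extension $L_0/K$
over which each $\rhobar_j$ has cyclotomic determinant. As in \cite[\S1]{Tay},
there is a smooth, geometrically connected variety over $L_0$, with real points,
classifying Hilbert-Blumenthal abelian varieties $A$ with $A[\lambda]\simeq
\rhobar_j$ and $A[\mathfrak l]\simeq C[7]$. Here $\lambda$ and $\mathfrak l$ are
suitable primes of the field of real multiplication, and we extend coefficients
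as needed.

Enlarge $L_0$ solubly, so that these finitely many varieties have points with
potentially good reduction at all places above $7pp'$. Apply Moret-Bailly's
theorem \cite[Proposition 2.1]{HSBT} to the Weil restriction to $K$ of their
product, as in \cite{Gee}. This gives $K'$, and such abelian varieties $A$ over
$K'L_0$. Theorem \ref{lifting}(1) at $\mathfrak l$ shows that each $A$ is
modular over $FK'L_0$. So $T_\lambda A$ is the required lift.
\end{proof}

\subsection{}
Let $F$ be as in the lemma, with $p$ split completely in $F$. Let $\pi$ be one
of the $\pi_j$, of partial weight one, and restrict $\rho$ to $F$. Identify the
real places of $F$ with the places $w|p$ through $\iota$, and let $\Sigma$ be
the set of $w$ with $m_w=0$. For $w\in\Sigma$ the representation $\rho$ is
unramified at $w$, with Frobenius eigenvalues $\alpha_w\ne\beta_w$.

\begin{lemma}\label{approx}
Order each pair $(\alpha_w,\beta_w)$ arbitrarily. For $n$ in an infinite set
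there are eigenforms $g_n$ over $F$, of bounded level prime to $p$, whose Galois
representations converge to $\rho$, with the following properties. The weight of
$g_n$ is $k_w$ outside $\Sigma$ and $1+2(p-1)p^n$ on $\Sigma$. At $w\in\Sigma$
it is ordinary, and its unit root tends to $\alpha_w$.
\end{lemma}
\begin{proof}
Deform $\rhobar$ with fixed determinant and ramification set. At a ramified
$w\nmid p$ use the reduced flat lifting ring, of dimension $4$. At $w|p$ outside
$\Sigma$ use the crystalline lifting ring of weights $\pm m_w$, of dimension
$5$.

For $w\in\Sigma$, consider lifts together with a stable line and the character
$\delta$ on that line. Here $\delta$ lifts one of the two unramified characters
of $\rho$, the choice being dictated by the ordering. The restriction of
$\delta$ to inertia makes this a scheme over $\Lambda_w=\cO[[T_w]]$. It is
formally smooth over $\Lambda_w$, of total dimension $6$, because the
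obstructions lie in $H^2$ of an unramified character, which vanishes. Forgetting
the line is proper and generically injective, and we take the image as the local
condition.

Let $R$ be the global ring, an algebra over
$\Lambda=\widehat\bigotimes_{w\in\Sigma}\Lambda_w$. The usual presentation over
the local rings \cite[\S4.1]{Kis07} shows that every component of $R$ has
dimension at least
\[
1+2|\Sigma|+([F:\Q]-|\Sigma|)-[F:\Q]=\dim\Lambda .
\]
Let $x_n$ be the point of $\Lambda$ at which each $\delta$ is inertially the
$(p-1)p^n$-th power of the cyclotomic character. The fibre over $x_n$ of the
scheme of lifts with a line is $\cO$-flat, and its points are ordinary and
crystalline. By Theorem \ref{lifting}(2), the fibre of $R$ over $x_n$ is finite
over $\cO$. Hence $R$ is finite over $\Lambda$, and a component through $\rho$
dominates $\Lambda$.

The $x_n$ tend to the image of $\rho$. Take an element of this component which
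separates the points in the fibre through $\rho$, and apply continuity of roots
to its minimal polynomial over $\Lambda$. We get points above the $x_n$, of
bounded degree, with a subsequence tending to $\rho$. They are modular by
Theorem \ref{lifting}(1).
\end{proof}

\begin{prop}\label{BCreal}
Each $\pi_j$ has base change to every totally real $F/K$ such that $FK'/F$ is
soluble and one of $p,p'$ splits completely in $F$.
\end{prop}
\begin{proof}
In regular weight this is Theorem \ref{lifting}(1), so keep the notation above.
Let $\mathfrak n$ be a common level, prime to $p$. We remove from all forms the
Fourier coefficients not prime to $\mathfrak n$, enlarging the level
accordingly.

Let $X/\cO$ be the Hilbert modular variety of this level, and $\cL$ the line
bundle of weight $k$. We use the $q$-expansion principle, Koecher's principle,
and the integral Hecke operators, for which see \cite{ERX}. An eigenform of
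weight $2m+1$ with unitarily normalised eigenvalues $\lambda$ has Fourier
coefficients $\xi^m\lambda(\xi\mathfrak a)$, where $\mathfrak a$ runs over ideals
prime to $p$. The partial Hasse invariant $h_w$ has a reduced divisor $D_w$ on
the special fibre. Its power $h_w^{2p^n}$ lifts modulo $p^{n+1}$ with
$q$-expansion $1$.

At $w|p$ outside $\Sigma$, the Hecke eigenvalues of the $g_n$ tend to those of
$\pi_F$. This follows from Theorem \ref{galois}(3), since the crystalline
Frobenius varies continuously \cite{Kis08}. So the quotients
$g_n/\prod_{w\in\Sigma}h_w^{2p^n}$ converge to a formal section of $\cL$ on the
complement of $\bigcup_{w\in\Sigma}D_w$. Its eigenvalues are those of $\pi_F$,
except that $\lambda(w^i)=\alpha_w^i$ for $w\in\Sigma$. Since
$\alpha_w\ne\beta_w$, a linear combination of these sections over all orderings
gives a section $f$ whose $q$-expansion is a nonzero multiple of that of
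$\pi_F$. In particular $T_wf=(\alpha_w+\beta_w)f$ for $w\in\Sigma$.

We claim that $f$ extends across each $D_w$. The correspondence $T_w$ is finite
flat and preserves every $D_{w'}$, so it acts on polar parts along $D_w$. The
sheaf of polar parts is flat over $\cO/\varpi^M$. So if $f$ had a pole modulo
some $\varpi^M$, multiplying by a power of $\varpi$ would give a nonzero polar
part $\bar f$ on the special fibre which is an eigenvector of $T_w$.

Let $\mu\ge1$ be the largest order of a pole of $\bar f$, attained at a generic
point $x'$ of $D_w$. Write $x'=\phi(x)$, where $\phi$ is the partial Frobenius
at $w$. The correspondence has a single point above $x$, and it maps to $x'$.
Since the weight at $w$ is one, $T_w=U+V$ near $x$. Here $V$ is $\phi^*$ divided
by $h_w$, up to a unit, and $U(h_w^p\,\cdot)=h_wU(\cdot)$, up to a unit. As
$T_w$ preserves regular sections, $U$ takes them to sections with at most a
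simple pole. Therefore $U\bar f$ has a pole of order at most
$\lceil\mu/p\rceil+1$ at $x$, while $V\bar f$ has one of order exactly $p\mu+1$.
So $T_w\bar f$ has a pole of order greater than $\mu$, a contradiction.

Thus $f$ is a classical form, and it is cuspidal because its weight is not
parallel. It gives a representation which agrees with $\pi_F$ outside
$\mathfrak n$. At the remaining places the two have the same cuspidal support, by
Theorem \ref{galois}(1), and both are generic. So they are equal.
\end{proof}

\section{Changing signature}\label{signature}
In this section and the next, $K$ is a number field and $\pi$ is a unitary
cuspidal representation of $\GL_2(\A_K)$, with central character $\omega$. We
assume that $\pi_v$ has an Iwahori-fixed vector at finite $v$, is tempered at
complex $v$, and is of weight $k_v\ge1$ at real $v$.

\subsection{}
If $v$ is not real, write $\pi_v$ as the generic constituent of
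$\chi_{1,v}\times\chi_{2,v}$. In the Steinberg case take
$\chi_{1,v}/\chi_{2,v}=|\cdot|$. Let $Y_n(K_v)$ be the space of triples
$y=(X,\lambda,x)$, where $X\in M_n(K_v)$, $\lambda$ is a row and $x$ is a
column. The group $G=\GL_n(K_v)$ acts by
$y\cdot g=(g^{-1}Xg,\lambda g,g^{-1}x)$. Let $A$ have rows $\lambda X^i$ and $B$
have columns $X^ix$, for $0\le i<n$. Put
\[
\begin{gathered}
\kappa(y)=\chi_{1,v}(\det A)\chi_{2,v}(\det B),\qquad q=\lambda x,\\
P(t)=\det(t-X),\qquad Q(t)/P(t)=\lambda(t-X)^{-1}x .
\end{gathered}
\]
If $v$ is real, let $Y_n(K_v)$ be the disjoint union of the spaces
$\Herm(V)\times V$, where $V$ runs over the $n$-dimensional complex Hermitian
spaces of all signatures, each with a fixed orthonormal basis. Take $G=U(V)$ and
\[
\kappa=(\det B/|\det B|)^{k_v-1},\qquad q=\langle x,x\rangle,\qquad
Q/P=\langle(t-X)^{-1}x,x\rangle .
\]

In both cases a \emph{regular} pair $(P,Q)$, meaning one with $\Res(P,Q)\ne0$,
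corresponds to a single orbit. That orbit is closed and has trivial stabiliser.
For $y$ in it and $f\in\cS(Y_n(K_v))$, put
\[
O(P,Q;f)=\int_G(f\kappa)(y\cdot g)\,dg .
\]
Let $\cF$ be the Fourier transform in $X$ for the quadratic form
$\frac12\tr X^2$. Let $\cW$ be the Fourier transform in the remaining variables
for the form $q$. We normalise both as Weil operators, that is, as the action of
$w_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. They commute
with each other and with $G$.

\begin{lemma}\label{whit}
Let $P$ be separable, $F=K_v[t]/P$, and $\xi=Q(t)/P'(t)\in F^\times$. There is a
Whittaker function $W$ on $\GL_2(F)$ such that
\[
O(P,Q;f)=|\xi|^{-1/2}W(\diag(\xi,1)),\qquad
O(P,Q;\cW f)=|\xi|^{-1/2}W(\diag(\xi,1)w_0).
\]
It belongs to the base change of $\pi_v$ if $v$ is real, and to the principal
series induced from the $\chi_{i,v}\circ N_{F/K_v}$ otherwise.
\end{lemma}
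\begin{proof}
Suppose that $v$ is not real. Let $X$ be multiplication by $t$ on $F$, and
identify rows with $F$ by the trace form. Then $\xi=\lambda x$ in $F$, and
$\kappa$ is a constant times $\chi_{1,v}(N\lambda)\chi_{2,v}(Nx)$. Integrating
$f$ over $F^\times\backslash G$ against a cutoff gives $\Phi\in\cS(F^2)$ with
\[
O(P,Q;f)=\int_{\lambda x=\xi}\Phi(\lambda,x)
\chi_{1,v}(N\lambda)\chi_{2,v}(Nx)\,d^\times x .
\]
Replacing $f$ by $\cW f$ replaces $\Phi$ by its Fourier transform. This is the
construction of the Whittaker model from the Weil representation
\cite[\S\S1--6]{JL}.

For real $v$ the same argument applies, with $F\otimes_\R\C$ in place of $F^2$.
A real factor of $F$ gives the theta lift of $(z/|z|)^{k_v-1}$, which is
$\pi_v$. A complex factor gives the principal series induced from this character
and its inverse, which is the base change of $\pi_v$.
\end{proof}

Call $f$ \emph{admissible} if $W$ belongs to the base change of $\pi_v$ for
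every separable $P$. This is automatic unless $\pi_v$ is a twist of Steinberg,
and it is preserved by $\cW$. For given $P$ and finite $v$, every $W$ in the
base change of $\pi_v$ comes from an admissible $f$. To see this, spread $\Phi$
out over a neighbourhood of the orbit of $X$.

For adelic $f=\bigotimes f_v$, put
\[
\Theta_n(f)=\sum_{(P,Q)}\prod_vO(P,Q;f_v),
\]
the sum being over regular pairs with coefficients in $K$. An element of $G$
carrying a standard representative to $y$ is bounded by powers of $\|y\|$ and
$|\Res(P,Q)|^{-1}$. The pairs that contribute lie in a lattice. So the product
formula shows that the sum converges absolutely, and continuously in $f$.

By Lemma \ref{whit}, the terms with a given separable $P$ add up to a Whittaker
expansion $\sum_{\xi}W(\diag(\xi,1))$. For $\cW f$ we get the value of the same
expansion at $w_0$. So for admissible $f$,
\begin{equation}\label{voronoi}
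\Theta_n(\cW f)=\Theta_n(f),
\end{equation}
provided that every $P$ which contributes is separable and that $\pi$ has base
change to $K[t]/P$.

\subsection{}
Fix $q\in K_v^\times$, and let $e$ be the last basis vector. Every orbit with
this value of $q$ has a point with $(\lambda,x)=(qe^t,e)$, or with
$x=|q|^{1/2}e$ in the real case. The stabiliser of this normalisation is the
group $G_1$ of rank $n-1$. Write
\[
X=\begin{pmatrix}X_1&x_1\\ \lambda_1&a\end{pmatrix},\qquad
y_1=(X_1,\lambda_1,x_1)\in Y_{n-1}.
\]
In the real case $y_1=(X_1,x_1)$, and we multiply the form on $e^\perp$ by the
sign of $q$. Direct calculation gives
\[
Q=qP_1,\qquad P=(t-a)P_1-Q_1,\qquad
\tfrac12\tr X^2=\tfrac12\tr X_1^2+q(y_1)+\tfrac12a^2 .
\]
Moreover $\kappa(y)/\kappa(y_1)$ is constant once $q$, and the signature in the
real case, are fixed. Integrate $f$ over $G_1\backslash G$ against a cutoff, and
include this constant. We get a Schwartz function $f^q(a,y_1)$ satisfying
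\begin{equation}\label{slice}
O(P,Q;f)=O(P_1,Q_1;f^q(a,\cdot)),\qquad (\cF f)^q=\cF_a\cW\cF f^q,
\end{equation}
where $\cF_a$ is the Weil operator in $a$.

\begin{lemma}\label{adm}
If $f$ is admissible, so are the slices $f^q(a,\cdot)$ and $\cF f$.
\end{lemma}
\begin{proof}
We may assume that $\pi_v$ is a twist of Steinberg. Let $P$ be separable, and
let the component of $\xi$ in one field factor of $F$ tend to $0$. Then
$O=c_1\chi_{1,v}(N\xi)+c_2\chi_{2,v}(N\xi)$, where $c_1,c_2$ are locally
constant in $P$ and in the other components. Admissibility means that $c_2$
always vanishes. Equivalently, $O$ is bounded near each pair with $P$ separable
and $\gcd(P,Q)$ irreducible.

By local constancy, it is enough to test the pairs with $Q=0$, and those with
$q\ne0$ and $Q$ separable. Since $\gcd(P_1,Q_1)=\gcd(P,Q)$, the condition at
pairs of the second kind is the admissibility of the slices. By \eqref{slice}
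and induction on $n$, it is preserved by $\cF$.

At a pair with $Q=0$, the coefficient $c_2$ is a multiple of an orbital integral
of $f_0(X)=\int f(X,\lambda,0)\,d\lambda$. If $f$ is admissible, all regular
semisimple orbital integrals of $f_0$ vanish. By Harish-Chandra's density
theorem, the same is true of its Fourier transform.
\end{proof}

For finite $v$, we define \emph{good} functions by induction on $n$. Every
function on the point $Y_0$ is good. A function $f$ on $Y_n$ is good if each $g$
obtained from it by repeatedly applying $\cF$ and $\cW$ has two properties.
First, $g$ is supported where $q\ne0$ and $P$ is separable. Second, the
functions $y_1\mapsto g((X,qe^t,e)\cdot h)$ are good for all $q$, $a$ and
$h\in G$. Good functions form a $G$-stable space, and their slices are good.

\begin{prop}\label{fourier}
Suppose that $\pi$ has base change to all extensions of degree less than $n$. If
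$f$ is admissible and some $f_v$ is good, then $\Theta_n(\cF f)=\Theta_n(f)$.
\end{prop}
\begin{proof}
Only pairs with $q\ne0$ contribute, so \eqref{slice} gives
\[
\Theta_n(\cF f)=\sum_{q\in K^\times}\sum_{a\in K}
\Theta_{n-1}\bigl((\cF_a\cW\cF f^q)(a,\cdot)\bigr).
\]
Remove $\cF_a$ by Poisson summation, $\cW$ by \eqref{voronoi}, and $\cF$ by
induction. What remains is $\Theta_n(f)$.
\end{proof}

\subsection{}
The next two lemmas show that $\cF$ can take split polynomials to polynomials of
any local type. We write $O(P,\xi;f)$ for $O(P,Q;f)$.

\begin{lemma}\label{packets}
Let $v$ be finite, $F/K_v$ \'etale of degree $n$, and $c\ge1$. There are a good
$f$, supported where $P$ has distinct roots in $K_v$, and a nonempty open set of
$P$ with $K_v[t]/P\simeq F$, with this property. For each such $P$, the function
$\xi\mapsto O(P,\xi;\cF f)$ is nonzero and is supported in one coset of
$1+\mathfrak p_v^c\cO_F$.
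\end{lemma}
\begin{proof}
For $z=(y,y^*)\in Y_n^2$, let $\cS(z,R)$ be the space of functions supported
within $R$ of $y$ whose full Fourier transform is supported within $R$ of $y^*$.
The operators $\cF$ and $\cW$ act on these spaces through rotations of $z$, such
as $(X,X^*)\mapsto(X^*,-X)$. The rotations preserve the variety
\[
M=\{z:[X,X^*]+x\lambda^*-x^*\lambda=0\},
\]
which is irreducible by \cite[Theorem 1.2]{CB}. If $(\lambda,x)=(qe^t,e)$ and
$z\in M$, then the blocks of $X$ and $X^*$ form a point $z_1$ of the same
variety for $n-1$. Conversely, let $X$ and $X^*$ be such that the upper left
block of $[X,X^*]$ vanishes. Then we can solve for $\lambda^*$ and $x^*$.

Call $z\in M$ generic if each of its rotations is regular, has $q\ne0$ and $P$
separable, and has $z_1$ generic. By induction and the converse just noted, each
of these open conditions holds somewhere on $M$. So generic points are Zariski
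dense.

If $z$ is generic and $R$ is fixed, then $\cS(bz,R)$ consists of good functions
when $b\in K_v$ is large. The conditions on supports are clear. For the slices,
only elements $h$ that are $1+O(b^{-1})$ modulo scalars and $G_1$ matter. So the
slices lie in $\cS(bz_1,R')$ with $R'$ fixed, and induction applies.

Now take $X$ diagonal with distinct entries. Take $X^*$ to be diagonal apart
from its last row and column, whose off-diagonal entries are nonzero. By partial
fractions we can choose $X^*$ to generate $F$. This gives a point of $M$ with
trivial stabiliser, hence a smooth point. So there is a generic $z$ nearby, with
$X$ split and $X^*$ generating $F$.

Let $(y_0,y_0^*)$ be the rotation of $z$ given by $\cF$. Define $f$ by taking
$\cF f$ to be the additive character of frequency $by_0^*$ on a fixed small ball
about $by_0$. The orbit of $by_0$ meets this ball only for $g=1+O(b^{-1})$. The
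equation of $M$ says that $y_0^*$ annihilates the tangent space to the orbit of
$y_0$. So the character is constant on the intersection, if the ball is small
enough, and the orbital integral at $by_0$ is nonzero. On the ball, $\xi$ varies
only by a factor $1+O(b^{-1})$. Take $b$ large.
\end{proof}

\begin{lemma}\label{wave}
Let $v$ be real, and let $F/\R$ be \'etale of degree $n\ge3$. There is a
nonempty open set of $P$ with $\R[t]/P\simeq F$ and with this property. For
every character $\eta$ of $F^\times$ with $|\eta|=|\cdot|^\sigma$ and
$0<\sigma<1$, there is a compactly supported $f$, supported where $X$ has
distinct real eigenvalues, such that
\[
\int O(P,\xi;\cF f)\,\eta(\xi)\,d^\times\xi\ne0 .
\]
\end{lemma}
\begin{proof}
Let $\mathcal C\subset\Herm(V)$ be the open cone of operators with distinct real
eigenvalues. The map $g\mapsto\int O(P,\xi;g)\eta(\xi)\,d^\times\xi$ is a
tempered distribution $D$ on $\Herm(V)\times V$. If it killed all the functions
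$\cF f$, its Fourier transform would vanish on $\mathcal C\times V$. By
\cite[Lemma 8.1.7]{Hor}, its wave front set would then contain no covector
$(Y,c)$ with $Y\in\mathcal C$. We will exhibit such a covector.

Let $X$ have characteristic polynomial $P$, and let $z_i$ be the coordinates of
$x$ in an eigenbasis varying smoothly with $X$. Near $X$, the distribution $D$
is the product of three factors: the delta function of the orbit of $X$, a
nowhere vanishing smooth function, and $\prod_i\eta_i(z_i)$. Here the $\eta_i$
are characters of $\C^\times$ of modulus $|z|^{2\sigma-2}$. The Fourier
transform of each $\eta_i$ is a nonzero multiple of a character.

Let $V=V_1\oplus V_2$ be an $X$-stable orthogonal decomposition, and let
$x\in V_1$ have all its $V_1$-coordinates nonzero. It follows that the wave
front set at $(X,x)$ contains every covector conormal to
$U(V)\cdot(\{X\}\times V_1)$. The first components of these covectors include
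all operators
\[
Y=Y_1+Y_2+B+B^*,\qquad Y_i\in\R[X_i],\qquad X_2B-BX_1=cx^*,\quad c\in V_2 .
\]

Take $\dim V_1=1$ if $F$ has a real factor, and $\dim V_1=2$ otherwise. Let
$P_2$ define the remaining factors of $F$, so that $\deg P_2\ge2$. Choose a
monic $R$ of degree $\deg P_2+1$, prime to $P_2$, with distinct real roots.
Write $R=(t-a)P_2-Q_2$, and perturb its constant term so that $R(a)\ne0$. Let
$(V_2,X_2,b)$ have invariants $(P_2,Q_2)$. Choose a real $t_1$ which is not a
root of $P_2$, and $x\in V_1$ with $\langle x,x\rangle=1$. Set $Y_1=a$,
$Y_2=X_2$ and $c=(X_2-t_1)b$.

If $\dim V_1=1$, take $X_1=t_1$. Then $B=bx^*$, and $Y$ has characteristic
polynomial $R$. If $\dim V_1=2$, let $V_1$ be a hyperbolic plane, and take
$X_1=t_1+\varepsilon J$ with $J$ self-adjoint and $J^2=-1$. As
$\varepsilon\to0$, the operator $B$ tends to $bx^*$, and the characteristic
polynomial of $Y$ tends to $(t-a)R$. So in both cases we get $Y\in\mathcal C$,
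and this persists under small changes of $X$.
\end{proof}

\subsection{}
We can now prove the main result of this section.

\begin{theorem}\label{BCall}
Let $\pi$ be a Hilbert modular form over $K$ with Iwahori-fixed vectors at all
finite places, unramified above two primes $p\ne p'$. Suppose that $\pi$ has
base change to each totally real extension in which all places above $p$, or all
places above $p'$, split completely. Then it has base change to every finite
extension of $K$.
\end{theorem}
\begin{proof}
We use induction on $n=[F:K]$. For $n\le2$ this is quadratic base change, so let
$n\ge3$. Let $S$ be the set of places above $p$.

We first record what happens on $\Re s\ge1$. Write $\lambda(w)$ for the
eigenvalues of $\pi_F$. Rankin-Selberg theory over $K$ and the bound of
\cite{BB} give
\[
\sum_w|\lambda(w)|^2Nw^{-s}\le n\log\frac1{s-1}+O(1)\qquad(s\to1^+).
\]
So the Euler products $L(s,\pi_F\otimes\eta)$ converge absolutely for $\Re s>1$.
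By Bessel's inequality, at most $n$ unitary Hecke characters $\eta$ can give a
pole at $s=1$. The same holds for the contragredient.

Apply Lemma \ref{packets} at $S$, with $c$ large, and Lemma \ref{wave} at the
real places. By weak approximation, $F=K[t]/P$ with $P$ in all the resulting
open sets. Let $f_v$ be given by Lemma \ref{packets} for $v\in S$. For real $v$,
let $f_v$ be any Schwartz function whose support in $X$ is a compact set of
operators with distinct real eigenvalues. Elsewhere let $f_v$ be admissible.

Every polynomial contributing to $\Theta_n(f)$ is totally real and split at $S$.
So \eqref{voronoi} holds for $f$. Proposition \ref{fourier}, applied to $f$ and
to $\cW f$, then gives
\[
\Theta_n(\cW\cF f)=\Theta_n(\cF f).
\]
At finite places outside $S$, the function $\cF f_v$ is an arbitrary admissible
function, by Lemma \ref{adm}. At one such place, multiply it by the indicator
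functions of shrinking neighbourhoods of $P$. In the limit only $P$ contributes,
and we obtain
\begin{equation}\label{hecke}
\sum_{\xi\in F^\times}W(\diag(\xi a,1))
=\sum_{\xi\in F^\times}W(\diag(\xi,1)w_0\diag(a,1))
\end{equation}
for $a=1$. Here $W$ is a Whittaker function of $\pi_F$ which is arbitrary at the
finite places outside $S$. Translating at those places, and using weak
approximation, we get \eqref{hecke} for every $a\in\A_F^\times$.

At $S$, the function $W(\diag(\xi,1))$ is supported in one coset of a small
group of units. It has a nonzero Fourier coefficient at some character $\eta_0$
of the local units. This remains so after twisting $\eta_0$ by any character
trivial on that small group. So, as $c$ is large, we may take $\eta_0$ highly
ramified at every place above $p$.

Let $\eta$ be any unitary Hecke character extending $\eta_0$. Its local
$L$-factors at $S$ are $1$, and its local zeta integrals there are nonzero
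monomials. Hecke's argument applied to \eqref{hecke} shows that the global zeta
integral of $W$ against $\eta$ is entire and satisfies its functional equation.
By Lemma \ref{wave}, the archimedean zeta integral can be made nonzero at any
given point with $\frac12\le\Re s<1$. So $\Lambda(s,\pi_F\otimes\eta)$ is
meromorphic, satisfies the functional equation, and is holomorphic for
$\frac12\le\Re s<1$. It is holomorphic for $\Re s\ge1$ by the second paragraph,
since $\eta_0$ is highly ramified. Replacing $f_v$ by $\cW f_v$ at the real
places gives the same for the dual $L$-function. So it is nice.

By Theorem \ref{converse}, $\pi_F$ agrees outside $S$ with an automorphic
representation. This is cuspidal, since otherwise it would come from two
algebraic Hecke characters (up to the usual twist), contradicting Lemma
\ref{dense}. Now repeat the argument with $p'$, and apply strong multiplicity
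one.
\end{proof}

\section{Tensor products}\label{tensor}
In this section $K$ is totally complex. We assume that $\pi$ has base change to
every finite extension of $K$. Put $\chi_i=\bigotimes_v\chi_{i,v}$. These
characters of $\A_K^\times$ need not be trivial on $K^\times$, but
$\chi_1\chi_2=\omega$ is.

\begin{theorem}\label{T}
Let $\sigma$ be a unitary cuspidal representation of $\GL_d(\A_K)$, tempered at
infinity. Let $S$ be a set of at least two finite places, finite and containing
those where $\pi$ or $\sigma$ ramifies. There is an automorphic representation
of $\GL_{2d}(\A_K)$ whose parameter at each $v\notin S$ is the tensor product of
those of $\pi_v$ and $\sigma_v$.
\end{theorem}

\subsection{}
Let $H_n=\GL_n\times\GL_n$ and $\chi(g,h)=\chi_1(\det g)\chi_2(\det h)^{-1}$.
Let $Z_n$ consist of the $(\gamma,\gamma',\lambda,x)$, and $Z_n^*$ of the
$(\gamma,\gamma',u,u')$. Here $\gamma,\gamma'\in\GL_n$, while $\lambda,u'$ are
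rows and $x,u$ are columns. The element $(g,h)$ sends $\gamma$ and $\gamma'$ to
$g^{-1}\gamma h$ and $g^{-1}\gamma'h$, and it sends $(\lambda,x,u,u')$ to
$(\lambda g,h^{-1}x,g^{-1}u,u'h)$.

On $Z_n$, let $A$ have rows $\lambda(\gamma'\gamma^{-1})^i$ and $B$ have columns
$(\gamma^{-1}\gamma')^ix$. Put $\kappa=\chi_1(\det A)\chi_2(\det B)$. Define
orbital integrals $O$ over $H_n$, and their sum $\Theta_n$ over the regular
rational orbits, as before. The map
\[
\iota(\gamma,\gamma',u,u')=({}^t\gamma^{-1},{}^t\gamma'^{-1},{}^tu,{}^tu')
\]
identifies $Z_n^*$ with $Z_n$. A star denotes a construction transported by
$\iota$, with $\chi_i^{-1}$ in place of $\chi_i$. The transform
\[
\hat f(\gamma,\gamma',u,u')=|\det\gamma|\int
f(\gamma,\gamma',\lambda,x)\,\psi(\lambda u+u'x)\,d\lambda\,dx
\]
commutes with $H_n$.

Normalise $\gamma=1$, and integrate out one factor of $H_n$. This recovers the
orbital integrals of section \ref{signature} with $X=\gamma'$, and it turns
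$f\mapsto\hat f$ into $\cW$. The weight $\kappa^*$ becomes $\kappa$ times
$\omega$ of an invariant, a factor which is $1$ on rational orbits. So the proof
of \eqref{voronoi} gives
\begin{equation}\label{voronoi2}
\Theta_n^*(\hat f)=\Theta_n(f)
\end{equation}
for admissible $f$ to which only separable $P$ contribute.

Put $q=\lambda\gamma x$ and $q'=\lambda\gamma'x$. Every orbit with $qq'\ne0$
contains a point
\[
y=\left(\begin{pmatrix}1&u\\0&1\end{pmatrix}
\begin{pmatrix}\gamma_1&0\\0&q\end{pmatrix}
\begin{pmatrix}1&0\\u'&1\end{pmatrix},\
\begin{pmatrix}\gamma_1'&0\\0&q'\end{pmatrix},\ e^t,\ e\right),
\]
where $y_1=(\gamma_1,\gamma_1',u,u')\in Z_{n-1}^*$ is unique up to $H_{n-1}$.
Row reduction of the vectors $e^t(\gamma\gamma'^{-1})^i$, and the transposed
calculation, give
\[
\begin{gathered}
\det A(y)=\delta\det B(\iota y_1),\qquad\det B(y)=\delta\det A(\iota y_1),\\
\delta=\pm(q\det\gamma'/\det\gamma)^{n-1}/\det\gamma_1' .
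\end{gathered}
\]
Hence $\kappa(y)=\omega(\Delta)\kappa^*(y_1)$, where
$\Delta=\delta\det A(\iota y_1)\det B(\iota y_1)$ is an invariant. This is the
key point: the non-automorphic characters combine into $\omega$.

Fix $q$ and $q'$, and integrate $f$ over $H_{n-1}\backslash H_n$ against $\chi$
and a cutoff. The result is a Schwartz function on $Z_{n-1}^*$. Write it as the
transform $\hat f_{q,q'}$ of a function $f_{q,q'}$ on $Z_{n-1}$. Then
$O(y;f)=\omega(\Delta)O^*(y_1;\hat f_{q,q'})$. So if orbits with $qq'=0$ do not
contribute,
\begin{equation}\label{rec1}
\Theta_n(f)=\sum_{q,q'\in K^\times}\Theta_{n-1}^*(\hat f_{q,q'}).
\end{equation}

Locally, $n$ iterations of $f\mapsto f_{q,q'}$ give a function on $T\times T$.
This process has a right inverse $\cE$ on $C_c^\infty(T\times T)$. At each step,
apply the Fourier transform to get a function $\varphi(q,q',y_1)$. Then extend
it to $Z_n$ by
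\[
y\cdot h\longmapsto\int_{H_{n-1}}\varphi(q,q',y_1h_1)\,c(h_1^{-1}h)\,dh_1,
\]
and by zero where $qq'=0$. Here $c\in C_c^\infty(H_n)$ satisfies $\int c\chi=1$.

\begin{lemma}\label{tropical}
Let $v$ be finite and $\varphi\in C_c^\infty(T\times T)$. Let $\eta$ be a
sufficiently ramified character, and $f=\cE(\eta(\det t)^{-1}\varphi(t,t'))$.
Then the orbital integrals of $f$, of $\hat f$, and of all their iterated slices
are supported in compact sets of regular orbits on which $P$ is separable and
$qq'\ne0$. In particular all these functions are admissible.
\end{lemma}
\begin{proof}
On an orbit in $Z_k$ where $P$ has distinct roots $t_i\in K_v$, define
coordinates by
\[
G(z)=\lambda(\gamma^{-1}-z\gamma'^{-1})^{-1}x=\sum_i\frac{a_i}{1-z/t_i},
\qquad b_i=a_it_i .
\]
Thus $a=\xi$. There is an element $y_\eta$, whose valuation is minus the
conductor of $\eta$ up to a constant, with this property \cite[4.16]{Del}.
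Twisting $\eta$ by a character $\nu$ of bounded conductor multiplies its
$\gamma$-factor by $\nu(y_\eta)^{-1}$. Put $\tau=y_\eta^2$.

Call a function of $(a,b)$ \emph{separated} if it is a multiple of
\[
\eta\Bigl(\prod_ia_i\Bigr)^{-1}
\phi\bigl((\tau^ia_i/\alpha)_i,(\tau^{-i}b_i/\beta)_i\bigr).
\]
Here $\alpha,\beta\in K_v^\times$, and $\phi$ lies in a finite-dimensional
subspace of $C_c^\infty((K_v^\times)^{2k})$ which does not depend on $\eta$.

By Lemma \ref{whit} and the local functional equation, $f\mapsto\hat f$
multiplies Mellin transforms in each $a_i$ by two $\gamma$-factors. So on
separated functions it acts through the substitution
$(a_i^*,b_i^*)=(\tau/a_i,\tau/b_i)$, up to a constant and characters of bounded
conductor. After reversing the order of the indices, the result is separated,
with $\eta^{-1}$ in place of $\eta$. The same holds for the inverse transform.

For slices, taking a Schur complement gives
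\[
G(z)^{-1}=\frac1q-\frac z{q'}-\sum_{j<k}\frac{zb_j^*}{1-zt_j^*},
\]
where the starred coordinates are those of $y_1$. On the support of a separated
function, $G(z)$ is close to $a_{j+1}-b_j/z$ when
$|t_j|\ll|z|\ll|t_{j+1}|$. Hensel's lemma therefore gives
\[
(q,\ q',\ a_j^*,\ b_j^*)=(a_1,\ b_k,\ a_{j+1}^{-1},\ b_j^{-1}),
\]
up to factors $1+O(\tau^{-1})$ whose logarithmic derivatives are also
$O(\tau^{-1})$. These factors are invisible to $\eta$ and to $\phi$, and the
change of variables is bijective on the regions concerned. So slicing also
preserves separated functions, in both directions.

Starting from $T\times T$, we find that the $k$-th function in the construction
of $f$ is separated, with $a_i\asymp\tau^{1-i}$ and $b_i\asymp\tau^{i-k}$.
Descending again from $\hat f$ gives the other assertions.
\end{proof}

\subsection{}
For adelic $f$, define
\[
\cZ_n(f)=\int_{N(\A)\backslash\GL_n(\A)}\int_{\bar N(\A)\backslash\GL_n(\A)}
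J_f(g,h)\,\chi(g,h)\,dh\,dg .
\]
Here $J_f(g,h)$ is the integral, over the compact quotient
$((N\times\bar N)(K)\backslash(N\times\bar N)(\A))^2$, of
\[
\sum_{\gamma,\gamma'\in\GL_n(K)}
f\bigl((n_1\gamma\bar n_1,\,n_2\gamma'\bar n_2,\,e^t,\,e)\cdot(g,h)\bigr)\,
\frac{\psi(n_2)\psi(\bar n_2)}{\psi(n_1)\psi(\bar n_1)} .
\]
As with any Whittaker coefficient, $J_f$ decays rapidly when a simple root of
$g$ or ${}^th^{-1}$ is large. It also decays rapidly when the last diagonal
entry of $g$ or $h^{-1}$ is large, and when $|\det g/\det h|$ is far from $1$.
So the integral converges absolutely.

Suppose that some $f_v$ is supported where $qq'\ne0$. Then only those
$\gamma,\gamma'$ with nonzero lower right entries $q,q'$ contribute. Factor them
as in the definition of $y$, and unfold the integrals over the last columns of
$N$ and the last rows of $\bar N$. The differences of the two sets of variables
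are $u$ and $u'$, and their integral is the inverse Fourier transform at
$(e^t,e)$. The remaining variables combine with $g$ and $h$ to give the integral
over $H_{n-1}\backslash H_n$. Thus
\begin{equation}\label{rec2}
\cZ_n(f)=\sum_{q,q'\in K^\times}\cZ_{n-1}(f_{q,q'}).
\end{equation}

\begin{prop}\label{identity}
Fix $v_0\in S$. For $v\in S-\{v_0\}$ let $f_v$ be as in Lemma \ref{tropical}.
Let $\hat f_{v_0}$ be as in the starred version of that lemma, with $\eta^{-1}$
in place of $\eta$. Let $f_v$ be arbitrary for $v\notin S$. Then
$\cZ_n(f)=\cZ_n^*(\hat f)$.
\end{prop}
\begin{proof}
By Lemma \ref{tropical}, the identities \eqref{voronoi2} and \eqref{rec1} apply
to $f$, to $\hat f$, and to all their slices. The identity \eqref{rec2} applies
to $f$ and its slices because of a place in $S-\{v_0\}$. It applies to $\hat f$
and its slices because of $v_0$. So induction on $n$ gives
$\cZ_n(f)=\Theta_n(f)$ and $\cZ_n^*(\hat f)=\Theta_n^*(\hat f)$. These are equal
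by \eqref{voronoi2}.
\end{proof}

\subsection{}
For generic local representations $\sigma,\tau$ of $\GL_n$, write
$\sigma_s=\sigma\otimes|\det|^s$. For $\Re s$ large, define $I_v(s;f)$ by the
formula for $\cZ_n$, with the averaged sum over $\gamma,\gamma'$ replaced by
pairing with $B_{\sigma_s}\otimes B_\tau$. Expand the Bessel distributions in
bases, and replace $h$ by ${}^th^{-1}$. This expresses $I_v$ as a sum of
products of two Rankin-Selberg integrals, one for
$\sigma_s\times\tau\otimes\chi_{1,v}$ and one for
$\sigma_s\times\tau\otimes\chi_{2,v}$. We use three consequences.
\begin{enumerate}
\item[(a)] For finite $v\notin S$, a suitable $f$ gives
$I_v=L(s,\sigma\times\tau\times\pi_v)$. For unramified data the unit function
does so.
\item[(b)] Let $I_v^*$ be formed from the contragredients. Then
$I_v^*(1-s;\hat f)$ equals
$\pm\gamma(s,\sigma\times\tau\times\pi_v,\psi)I_v(s;f)$. The signs are values at
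$-1$ of $\omega$ and of the central characters, so their product over all places
is $1$.
\item[(c)] The calculation of \eqref{rec2} shows that $I_v(s;\cE\varphi)$ is the
pairing of $j_\sigma\otimes j_\tau$ with $|\det t|^s\varphi$, up to a fixed
modulus character. It is entire. By Lemma \ref{bessel}, it is nonzero at any
given $s$ for some $\varphi$.
\end{enumerate}

Now insert into $\cZ_n$ the spectral expansions of the two kernels, which
converge absolutely with all derivatives \cite[\S4]{Art}. For a large constant
$C$ and a large finite set of places $S_1$, we get
\[
\cZ_n(f)=\iint c(\sigma,\tau)\int_{\Re s=C}
L^{S_1}(s,\sigma\times\tau\times\pi)\prod_{v\in S_1}I_v(s;f_v)
\,ds\,d\sigma\,d\tau .
\]
Here $\sigma$ and $\tau$ run over the generic unitary isobaric representations,
with $\sigma$ normalised modulo twists by $|\det|^{it}$. The factor $c$ is
nonzero almost everywhere. The expansion of $\cZ_n^*(\hat f)$ is the same, with
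contragredients, with $1-s$ in place of $s$, and on the line $\Re s=1-C$.

Proposition \ref{identity} allows us to insert any spherical Hecke operators
outside $S_1$. It also allows us to scale $\gamma$ by a positive real number at
infinity, which inserts a factor $X^s$ for any $X>0$. Combining the two gives
operators which act through the Hecke eigenvalues of $\sigma$ and $\tau$,
independently of $s$. These are bounded on the spectrum, are closed under
conjugation, and separate its points. By the Stone-Weierstrass theorem, the two
inner integrals agree for almost all $(\sigma,\tau)$ and every $X$. Their common
value decays rapidly as $X\to0$ and as $X\to\infty$. Mellin inversion therefore
gives an identity of \emph{entire} functions
\begin{equation}\label{FE}
L^{S_1}(s,\sigma\times\tau\times\pi)\prod_{v\in S_1}I_v(s;f_v)
=L^{S_1}(1-s,\tilde\sigma\times\tilde\tau\times\tilde\pi)
\prod_{v\in S_1}I_v^*(1-s;\hat f_v).
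\end{equation}
This holds for all cuspidal pairs, and for almost all members of each Eisenstein
family.

\begin{proof}[Proof of Theorem \ref{T}]
Let $\Xi$ be the product of the local tensor products. Let $\tau$ be unitary
cuspidal, of rank less than $2d$, and unramified at $S$. Add characters
$|\cdot|^{it_j}$ to whichever of $\sigma,\tau$ has the smaller rank, to get
isobaric representations $\sigma^+,\tau^+$ of equal rank $n$.

As $\tau$ and the $t_j$ vary, the Bessel distributions at $v\in S$ lie in
finitely many algebraic families, parametrised by unramified characters. By
Lemma \ref{bessel} and the Noetherian property, finitely many functions
$\varphi$ are enough to make (c) nonzero. So we can fix a Hecke character
$\eta$, independent of $\tau$, so ramified at $S$ that Lemma \ref{tropical}
applies to all of them and all the twisted $L$-factors at $S$ are $1$.

Apply \eqref{FE} to $\sigma^+\otimes\eta$ and $\tau^+$. The twist by $\eta$
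cancels the factor $\eta(\det t)^{-1}$ in the test functions. By (b) and (c), at
any given $s$ we can make $I_v$ and $I_v^*$ finite and nonzero for every
$v\in S$. At infinity, (c) lets us make either one of them finite and nonzero.
At the other places we use (a). We conclude that the finite part of the triple
product $L$-function is entire, and so is that of its dual. By (b), they satisfy
the functional equation.

The added characters contribute Rankin-Selberg $L$-functions. These satisfy
their own functional equations, and they are nonzero at any given $s$ for almost
all $t_j$. So the finite part of $\Lambda(s,\Xi\times(\tau\otimes\eta))$ is
entire, as is its dual, and the functional equation holds. Since $\Xi_\infty$ is
tempered and $\tau_\infty$ is unitary generic, the archimedean factors have no
poles in $\Re s\ge\frac12$. So $\Lambda$ is nice, and Theorem \ref{converse}
applies.
\end{proof}

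\section{The Sato-Tate Conjecture}\label{ST}
Return to the forms $\pi_1,\dots,\pi_r$, the primes $p,p'$, and the field $K'$
of section \ref{real}. Let $K_1/K$ be totally real. Assume that $p$ and $p'$
split completely in $K_1$, that $K_1K'/K_1$ is soluble, and that each $\pi_j$
acquires Iwahori-fixed vectors everywhere over $K_1$. By Proposition
\ref{BCreal} and Theorem \ref{BCall}, each $\pi_j$ has base change to every
finite extension of $K_1$.

\begin{prop}\label{sym}
Let $E\supset K_1$ be totally complex, and put $\Pi_j=\pi_{j,E}$. Then the
$\Pi_j$ are tempered. For all $b_j\ge0$, the product
$\Sym^{b_1}\Pi_1\boxtimes\dots\boxtimes\Sym^{b_r}\Pi_r$ agrees almost everywhere
with a cuspidal representation.
\end{prop}
\begin{proof}
Let $\Pi$ be one of the $\Pi_j$. Its eigenvalues have mean square $1$, so it is
tempered at infinitely many unramified places. Choose $S$ as in Theorem \ref{T},
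and such a place $v_1\notin S$. Let $\sigma$ be unitary cuspidal, unramified
outside $S$, and tempered at $v_1$ and at infinity.

The representation $\Pi\boxtimes\sigma$ given by Theorem \ref{T} is a
constituent of a representation induced from cuspidal representations
$\sigma_i$. Its Satake parameters at $v_1$ have modulus $1$, so the $\sigma_i$
have unitary central characters. The induced representation is then irreducible,
and each $\sigma_i$ has the properties assumed of $\sigma$. So we may iterate.
Every tensor power of $\Pi$ agrees outside $S$ with an isobaric sum of unitary
cuspidal representations. A Satake parameter $\alpha$ at $v\notin S$ thus
satisfies $|\alpha|^k<Nv^{1/2}$ for all $k$. Varying $S$, we see that $\Pi$ is
tempered. The same iteration now applies to all mixed tensor products of the
$\Pi_j$ and their duals.

Form a bipartite graph whose vertices are the cuspidal constituents of the
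products $1$, $\Pi$, $\tilde\Pi\boxtimes\Pi$,
$\Pi\boxtimes\tilde\Pi\boxtimes\Pi$, and so on. Join an even vertex $\sigma$ to
an odd vertex $\sigma'$ by as many edges as the order of the pole of
$L^S(s,\Pi\times\sigma\times\tilde\sigma')$ at $s=1$. This number is the
multiplicity of $\sigma'$ in $\Pi\boxtimes\sigma$, and also that of $\sigma$ in
$\tilde\Pi\boxtimes\sigma'$. So the ranks of the neighbours of a vertex add up
to twice its rank.

The graph is connected. It is infinite, because the archimedean parameters are
unbounded at a place of weight at least $2$. By \cite{HPR}, it is of type
$A_\infty$, $A_\infty^\infty$ or $D_\infty$. The vertex $1$ has only one
neighbour, which rules out $A_\infty^\infty$. Type $D_\infty$ would make $\Pi$
dihedral, contrary to Lemma \ref{dense}. So the graph is of type $A_\infty$, and
its vertices are twists of the $\Sym^b\Pi$. These are therefore cuspidal.

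For products we use induction on $r$. Put
$A_j^a=\Sym^{2a}\Pi_j\otimes\omega_j^{-a}$. Suppose that the product in the
statement is not cuspidal. By the Clebsch-Gordan rule and Rankin-Selberg theory,
some $A_r^a$ with $a>0$ is then isomorphic to one of the cuspidal
representations $\boxtimes_{j<r}A_j^{a_j}$. Taking tensor squares and comparing
the constituents of rank $3$ gives $A_r^1\simeq A_j^1$ for some $j<r$. So
$\Ad\rho_r$ and $\Ad\rho_j$ agree on an open subgroup. By Lemma \ref{dense} they
differ by a character. Its cube is trivial, by taking determinants, and its
square is trivial, by self-duality. So they are isomorphic, and $\pi_r$ is a
twist of $\pi_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of the main theorem]
By weak approximation and Krasner's lemma, there is an integer $d_0$ with the
following property. Given finitely many places where the $\pi_j$ are unramified,
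there is a totally real extension $M_1/K$ of degree $d_0$ in which these places
and $p,p'$ split completely, and over which every $\pi_j$ acquires Iwahori-fixed
vectors. Taking $K_1=M_1K'$ in Proposition \ref{sym} shows that the $\pi_j$ are
tempered.

Each irreducible representation of $\mathbb G$ has the form
$\bigotimes_j\Sym^{b_j}\otimes R$, with $R$ a representation of $\Gal(L/K)$. By
Weyl's criterion, we must show that for each nontrivial one the sum of its
traces over $Nv\le x$ is $o(x/\log x)$. If all $b_j=0$, this is Chebotarev's
theorem. Otherwise, apply Artin's induction theorem to $\Gal(LK'/K)$. We are
reduced to proving
\begin{equation}\label{last}
\sum_{Nv\le x}u(v)=o(x/\log x),\qquad
u(v)=\theta(v)\prod_j\tr\Sym^{b_j}(\pi_{j,M',v}).
\end{equation}
Here $v$ runs over the places of a field $M'$ with $LK'/M'$ cyclic, and $\theta$
is a character of finite order. The function $u$ is bounded.

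Put $M=M'\cap K'$, so that $K'/M$ is cyclic. Let $M_1$ be as above, and let
$E_0$ be imaginary quadratic. Proposition \ref{sym} applies with $K_1=MM_1$ and
$E=M'M_1E_0$. It gives a cuspidal representation of rank greater than $1$, whose
twisted $L$-function is holomorphic and nonzero on $\Re s\ge1$. So the analogue
of \eqref{last} holds over $E$ \cite[Appendix to Chapter I]{Ser68}. Let $r_E(v)$
be the number of places of $E$ of degree one over $v$. Then
\[
\sum_{Nv\le x}r_E(v)u(v)=o(x/\log x).
\]

By prescribing enough split places, we can choose $m$ such fields $E_i$, each of
degree at most $2d_0$ over $M'$, whose Galois closures over $M'$ are linearly
disjoint. By Chebotarev's theorem, the functions $r_{E_i}-1$ are pairwise
orthogonal in mean, and they are bounded by $2d_0$. So
$1-\frac1m\sum_ir_{E_i}$ has mean square $O(1/m)$. The Cauchy-Schwarz inequality
now bounds the sum in \eqref{last} by $(O(m^{-1/2})+o(1))\,x/\log x$. Since $m$
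is arbitrary, this completes the proof.
\end{proof}

More concretely, fix a conjugacy class in $\Gal(L/K)$, and square roots
$\zeta_j$ of the values of the $\omega_j$ on it. For $v$ with Frobenius in this
class, write the Satake parameters of $\pi_{j,v}$ as
$\zeta_je^{\pm i\theta_{j,v}}$. Then the points
$(\theta_{1,v},\dots,\theta_{r,v})$ are equidistributed in $[0,\pi]^r$ for the
measure $\prod_j\frac2\pi\sin^2\theta_j\,d\theta_j$.

\end{document}
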